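# Quasi-Polynomial Turing Kernels for Long Path and Cycle on General Graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that Long Path and Long Cycle admit deterministic Turing kernels of size $k^{O(\log k)}$ on all undirected graphs. Previously, Turing kernels below the bounds implied by running times were known only for restricted graph classes. Hermelin et al. [Algorithmica 2015] left open whether these problems are WK[1]-hard. Our result shows that they are not, unless every problem in WK[1] can be solved with oracle queries of quasi-polynomial size. On map graphs, the same algorithm is a polynomial Turing kernel. The proof uses a marking of portals, resembling that used by Fomin et al. [SoCG 2020] on unit disk graphs. Each round of marking halves the circumference of the part of the graph that is not yet under control, so $O(\log k)$ rounds suffice.

## 1 Introduction

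Kernelization asks how far an instance of a hard problem can be shrunk in polynomial time. Its standard negative examples are Long Path and Long Cycle. Here, we are given an undirected graph $G$ and an integer $k$, and must decide whether $G$ has a path (resp. cycle) on at least $k$ vertices. Neither problem has a polynomial kernel unless $\mathsf{NP}\subseteq\mathsf{coNP/poly}$ [4, 12]. The proof takes a disjoint union of many small instances, so it says nothing about algorithms that may solve small instances one at a time.

Such algorithms are called *Turing kernels*. A Turing kernel of size $f(k)$ decides the problem in polynomial time, using an oracle for instances of size at most $f(k)$. The Turing kernelization of Long Path has been open since 2008 [3]. Hermelin et al. [14] introduced the class WK[1] and conjectured that WK[1]-hard problems have no polynomial Turing kernels. They proved that the multicolored version of Long Path is WK[1]-complete, but left the problem itself unclassified. Our main result is the following.

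**Theorem 1.** *Long Path and Long Cycle admit deterministic Turing kernels of size $k^{O(\log k)}$.*

To our knowledge, the only earlier bounds on general graphs come from running times: an $f(k)n^{O(1)}$-time algorithm yields a kernel of size $f(k)$. That route cannot give Theorem 1 unless NP can be solved in quasi-polynomial time.

WK[1]-hardness is defined by polynomial-time reductions that increase the parameter at most polynomially. Composing such a reduction with Theorem 1 gives a conditional negative answer to the hardness question.

**Corollary 2.** *Neither Long Path nor Long Cycle is WK[1]-hard, unless every problem in WK[1] can be decided in polynomial time with NP queries of size $2^{O(\log^2 k)}$.*

The exceptional case would refute the quasi-polynomial form of the conjecture of Hermelin et al. We do not obtain a *polynomial* Turing kernel on general graphs, and that question remains open. We do obtain one on map graphs.

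**Theorem 3.** *Long Path and Long Cycle admit deterministic polynomial Turing kernels on map graphs. No representation of the input graph is needed.*

Fomin et al. [10] asked for such a kernel. They phrased the question for non-adaptive queries; we answer it under the standard definition, which allows adaptive ones.

Our marking resembles that in the algorithm of Fomin, Lokshtanov, Panolan, Saurabh and Zehavi for unit disk graphs [11]. They mark a few *portals* in each clique of a grid, and show that some solution moves between cliques only through portals. The unmarked part of a clique then acts as one unit, which can be summarized by a weight.

We work with small separators rather than cliques. We mark portals so that the solution cannot cross a given vertex set without visiting one. Consider a portal-free part that is attached to the rest of the set by four vertices. The solution crosses it at most eight times, so it can be summarized by polynomially many optimal path systems.

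What remains are 3-connected parts, which can be arbitrarily large. In each of them we mark a longest cycle. Deleting this cycle halves the circumference but may destroy 3-connectivity, so we mark new portals and repeat. Two invariants keep the recursion small. Parts that have become units are no longer counted in the circumference, and the boundary of a subproblem grows only additively.

### 1.1 Related Works on Turing Kernels for Long Path and Long Cycle

The first polynomial Turing kernel for a problem without a polynomial kernel is due to Binkele-Raible et al. [1]. The works closest to ours are the following two. Jansen [16] gave polynomial Turing kernels for Long Path and Long Cycle on planar, bounded-degree, claw-free and $K_{3,t}$-minor-free graphs. He used Tutte decompositions together with lower bounds on the circumference of large 3-connected graphs in these classes. No such bounds hold in general, as $K_{3,n}$ shows. Jansen, Pilipczuk and Wrochna [17] treated Long Path on graphs that exclude a topological minor, also in the presence of a small modulator.

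From these two works we take the Tutte decomposition and the outer loop of the algorithm, which finds a moderately large set with a small boundary and shrinks it using the oracle. Marking many disjoint connections between each pair of boundary vertices is a standard device; compare [5]. Our contribution is the recursion that combines these tools on arbitrary graphs.

On the algorithmic side, Long Path can be solved in randomized time $1.66^kn^{O(1)}$ [2], and a recent preprint announces subexponential parameterized algorithms for undirected paths and cycles [20]. On the side of hardness, Directed Feedback Vertex Set was recently shown to be WK[1]-hard [18]. We use none of these three results.

## 2 Preliminaries

Graphs are finite, simple and undirected, and logarithms are in base 2. For $R\subseteq V(G)$, let $N(R)$ be the set of vertices of $G$ outside $R$ that have a neighbor in $R$. The *circumference* $\mathrm{circ}(G)$ is the number of vertices of a longest cycle, or $0$ if $G$ is a forest. Taking a minor increases neither the circumference nor the length of a longest path.

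**Proposition 4** ([8]). *A 2-connected graph with a path on more than $k^2$ vertices has a cycle on at least $k$ vertices.*

**Tree decompositions.** Let $(T,\beta)$ be a tree decomposition of a graph $\Gamma$. The *adhesion set* of an edge $ab$ of $T$ is $\beta(a)\cap\beta(b)$. A vertex that occurs in bags on both sides of this edge belongs to its adhesion set. The *torso* of a node $a$ is obtained from $\Gamma[\beta(a)]$ by turning the adhesion set of every edge at $a$ into a clique.

**Proposition 5** ([19, 15]; see also [16]). *Given a graph $\Gamma$, we can compute in polynomial time a tree decomposition, called a Tutte decomposition, with the following properties. Every adhesion set has at most two vertices. If $|\beta(a)|>3$, then the torso of $a$ is 3-connected, and $\Gamma$ contains a subdivision of it with branch vertices $\beta(a)$.*

The next statement is obtained by closing a set under least common ancestors.

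**Proposition 6** ([9]). *Given a tree $T$ and $A_0\subseteq V(T)$, we can compute in polynomial time a set $A\supseteq A_0$ such that $|A|\le 2|A_0|$ and every component of $T-A$ has at most two neighbors in $A$.*

**Depth-first search.** We regard each vertex as one of its own ancestors. Every edge of a connected graph joins a vertex to one of its ancestors in a DFS tree. This gives the following.

**Observation 7.** *Let $B$ be a connected graph with no path on more than $p$ vertices, and fix a DFS tree of $B$. Every vertex has at most $p$ ancestors. If $S$ is closed under taking ancestors, then every component of $B-S$ has at most $p$ neighbors in $S$.*

**Oracle queries.** Long Path and Long Cycle are NP-complete, even on planar graphs [13]. Hence a query to any fixed language in NP can be translated into a query to either problem, with polynomial overhead. We therefore allow arbitrary NP queries.

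Fix a linear order on the edges of a graph. An edge set $F$ is *better* than $F'$ if $|F|>|F'|$, or if $|F|=|F'|$ and the first edge of $F\triangle F'$ belongs to $F$. This is a linear order on edge sets. It is preserved when the same edges, disjoint from both sets, are added to both. We compare subgraphs by their edge sets.

The best member of a family of edge sets defined by an NP condition can be found with polynomially many NP queries. We first determine the maximum size, and then decide on the edges one by one. These queries involve only the subgraph that is being searched.

## 3 Marking Scheme

Throughout this section, fix a graph $G$, an integer $k\ge3$ and $p=k^2$. Also fix a set $R_0\subseteq V(G)$ that is *tame*, meaning that

- $|N(R_0)|\le p$,
- $G[R_0]$ has no path on more than $p$ vertices, and
- $G[R_0\cup N(R_0)]$ has no cycle on at least $k$ vertices.

If $\mathrm{circ}(G)\ge k$, let $C$ be the best cycle of $G$. Our goal is to mark $k^{O(\log k)}$ vertices of $R_0$, including all vertices of $C$ in $R_0$, while inspecting only $G[R_0\cup N(R_0)]$. Statements that involve $C$ assume that it exists. All other statements are unconditional.

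**Definition 8 (Passage).** Let $R\subseteq R_0$. A *passage* through $R$ is a path with two distinct endpoints in $N(R)$ whose interior is a non-empty subset of $R$. A *passage of $C$* is a passage that is a subpath of $C$. The set $R$ is *light* if $C$ has at most eight passages through $R$.

**Observation 9.** *Let $R\subseteq R_0$. Every vertex of $V(C)\cap R$ is interior to a passage of $C$ through $R$. Moreover, $|V(C)\cap R|\le p\,|N(R)|$.*

*Proof.* By tameness, $C$ has a vertex outside $R\cup N(R)$. Hence every maximal subpath of $C$ in $R$ is preceded and followed by two distinct vertices of $N(R)$. Each vertex of $N(R)$ is an endpoint of at most two of the resulting passages, so there are at most $|N(R)|$ of them. Each has at most $p$ interior vertices. ∎

The subproblems of our recursion are defined next. Informally, $U$ is the part that still needs work, and the rest consists of units that hang on $U$.

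**Definition 10 (Piece).** A *piece* is a pair $(R,U)$ with $U\subseteq R\subseteq R_0$ such that $G[R]$ is connected and every component of $G[R\setminus U]$ has at most two neighbors in $U$. These components are its *pockets*. The piece is *sound* if all its pockets are light. Its *skeleton* is obtained from $G[U]$ by making the neighbors in $U$ of each pocket adjacent.

The skeleton is a minor of $G[R]$. If $U=\emptyset$, then $R$ itself is the only pocket.

**Marking Scheme.** The scheme is assembled from three operations.

**Operation I (portals).** Let $R\subseteq R_0$ and $t=|N(R)|$. For each pair of distinct vertices $x,y\in N(R)$, perform $tp+1$ rounds. In each round, choose the best $x$–$y$ passage through $R$ whose interior avoids the passages chosen earlier for this pair, if there is one. Let $\mathsf{Port}(R)$ be the union of the interiors of all chosen passages. Its vertices are the *portals* of $R$, and $|\mathsf{Port}(R)|\le t^3p^2$.

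**Operation II (summaries).** Let $R\subseteq R_0$ and $t=|N(R)|$. Consider each list of at most eight pairs of distinct vertices of $N(R)$. Choose the best system of internally disjoint passages through $R$ that connects these pairs, if there is one. Let $\mathsf{Sum}(R)$ be the union of the interiors of all chosen passages. Then $|\mathsf{Sum}(R)|\le 8p(t^2+1)^8$.

**Operation III (splitting).** Let $(R,U)$ be a piece with $U\neq\emptyset$ and skeleton $\Gamma$.

1. Compute a Tutte decomposition $(T,\beta)$ of $\Gamma$. Write $B_a$ for the torso of a node $a$.
2. For each $v\in\mathsf{Port}(R)$, select a node of $T$. If $v\in U$, its bag should contain $v$. Otherwise, its bag should contain all neighbors in $U$ of the pocket of $v$. Such a bag exists because these neighbors form a clique of $\Gamma$.
3. Extend the selected nodes to a set $A$ by Proposition 6, and let $Y=\bigcup_{a\in A}\beta(a)$. A *branch* at $a\in A$ is a component of $T-a$. It is *busy* if it contains a node of $A$.
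4. For each $a\in A$, define $S_a\subseteq\beta(a)$ as follows. If $|\beta(a)|\le p$, let $S_a=\beta(a)$. Otherwise, take the vertices of a longest cycle of $B_a$ and the adhesion sets of the edges from $a$ to its busy branches. Let $S_a$ consist of all ancestors of these vertices in a fixed DFS tree of $B_a$.
5. Let $S=\bigcup_{a\in A}S_a$. The *children* of $(R,U)$ are the pairs $(R',R'\cap Y)$, where $R'$ is a component of $G[R\setminus S]$ that contains a vertex of $\mathsf{Port}(R\setminus S)$.

**Putting the operations together.** The pieces of *level* $0$ are the pairs $(R,R)$, where $R$ is a component of $G[R_0]$ that contains a vertex of $\mathsf{Port}(R_0)$. A piece $(R,U)$ is processed as follows. If $U=\emptyset$, we mark $\mathsf{Sum}(R)$. Otherwise, we apply Operation III, mark $S$, and process the children on the next level. Lemma 15 will show that the children are indeed pieces. Let $W$ be the set of all marked vertices.

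We begin with two exchange arguments, which justify Operations I and II.

**Lemma 11.** *Let $R\subseteq R_0$. Every passage of $C$ through $R$ has an interior vertex in $\mathsf{Port}(R)$.*

*Proof.* Suppose that the interior of such a passage $Q$, with endpoints $x,y$, contains no portal. Then $Q$ is eligible in each of the $tp+1$ rounds for $x,y$. Hence every round chooses a passage that is better than $Q$. These passages have pairwise disjoint interiors. By Observation 9, the interior of one of them avoids $C$. Substituting it for $Q$ gives a cycle better than $C$, a contradiction. ∎

**Lemma 12.** *If $R\subseteq R_0$ is light, then $V(C)\cap R\subseteq\mathsf{Sum}(R)$.*

*Proof.* The passages of $C$ through $R$ form a system for one of the lists in Operation II. The rest of $C$ avoids $R$, so substituting any other system for the same list again gives a cycle. As $C$ is the best cycle, its system is the chosen one. ∎

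Our measure of progress comes from an elementary consequence of Menger's theorem.

**Lemma 13.** *If $Z$ is a longest cycle of a 3-connected graph $B$, then $\mathrm{circ}(B-V(Z))\le\mathrm{circ}(B)/2$.*

*Proof.* Let $Z'$ be a cycle disjoint from $Z$. There are three disjoint paths from $Z$ to $Z'$ whose interiors avoid both cycles. Any two of these paths can be completed to a cycle: on each of $Z$ and $Z'$, use the arc between their endpoints that contains the endpoint of the third path. Together, the three resulting cycles use every edge of $Z$ and of $Z'$ twice. None is longer than $Z$, so $3|Z|\ge2|Z|+2|Z'|$. ∎

We now analyze Operation III, keeping its notation. For $a\in A$, let $U_a=\beta(a)\setminus S_a$. The set $S_a$ always contains the adhesion sets between $a$ and its busy branches. This has two consequences.

**(F1)** A vertex of $U_a$ occurs in no bag of a busy branch at $a$. In particular, $S\cap\beta(a)=S_a$.

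**(F2)** If $u\in U_a$ and $v\in Y$ are adjacent in $\Gamma$, then $v\in\beta(a)$, and hence $uv\in E(B_a)$.

To see (F2), take a bag that contains $u$ and $v$. By (F1), its node is $a$ or lies in a branch at $a$ that is not busy. In the latter case, $v$ also occurs outside that branch because $v\in Y$. Hence $v\in\beta(a)$.

The next lemma says that everything outside $Y$ consists of units.

**Lemma 14.** *Let $D$ be a component of $G[R\setminus Y]$.*

1. *$|N(D)\cap R|\le4$.*
2. *If $(R,U)$ is sound, then $D$ is light.*
3. *If $D$ has a neighbor in $U_a$ for some $a\in A$, then $N(D)\cap R$ is a clique of $B_a$ with at most two vertices.*

*Proof.* Note that $N(D)\cap R\subseteq Y\subseteq U$. We distinguish two cases.

**Case I: $D\cap U=\emptyset$.** Then $D$ is a pocket of $(R,U)$, which gives items 1 and 2. Its neighbors in $R$ form a clique of $\Gamma$ with at most two vertices, so item 3 follows from (F2).

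**Case II: $D\cap U\neq\emptyset$.** A path that passes through a pocket joins two vertices that are adjacent in $\Gamma$. Therefore $D\cap U$ is connected in $\Gamma$, and every vertex of $N(D)\cap R$ is adjacent in $\Gamma$ to a vertex of $D\cap U$.

No vertex of $D\cap U$ occurs in a bag of $A$. Hence all bags that meet $D\cap U$ belong to one component $T'$ of $T-A$. Every vertex of $N(D)\cap R$ occurs both in a bag of $T'$ and in a bag of $A$. It thus lies in the adhesion set of one of the at most two edges leaving $T'$. This proves item 1.

We claim that $D$ contains no portal of $R$. By Step 2, every portal in $U$ belongs to $Y$. Any other portal lies in a pocket whose neighbors in $U$ all belong to $Y$. Such a pocket is itself a component of $G[R\setminus Y]$, and it is different from $D$. This proves the claim.

Now consider a passage of $C$ through $D$. If both its endpoints were outside $R$, it would be a passage through $R$ without an interior portal, contrary to Lemma 11. So it has an endpoint in $N(D)\cap R$. Each of these at most four vertices is an endpoint of at most two such passages. This proves item 2.

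Finally, suppose that $D$ has a neighbor $u\in U_a$. Then $u$ occurs in a bag of $T'$, so by (F1) the branch at $a$ that contains $T'$ is not busy. This branch therefore equals $T'$. Hence $N(D)\cap R$ lies in the adhesion set of the single edge between $T'$ and $a$, which proves item 3. ∎

**Lemma 15.** *Every child $(R',U')$ of $(R,U)$ is a piece, and $|N(R')|\le|N(R)|+p$. If $(R,U)$ is sound, then so is $(R',U')$. If $U'\neq\emptyset$, then $\mathrm{circ}(\Gamma)\ge3$, and the skeleton $\Gamma'$ of the child satisfies $\mathrm{circ}(\Gamma')\le\mathrm{circ}(\Gamma)/2$.*

*Proof.* Since $S\subseteq Y$, the components of $G[R'\setminus U']$ are components of $G[R\setminus Y]$. If $(R,U)$ is sound, they are light by Lemma 14. If $U'=\emptyset$, then $R'$ is one such component and has at most $4\le p$ neighbors in $R$, so we are done.

Otherwise, choose $u\in U'$ and $a\in A$ with $u\in U_a$. Then $|\beta(a)|>p$. Hence $B_a$ is a 3-connected minor of $\Gamma$, and $3\le\mathrm{circ}(B_a)\le\mathrm{circ}(\Gamma)$.

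Consider a vertex of $U_a$ and another vertex of $Y$. Suppose that they are adjacent in $G$, or that both have a neighbor in the same component of $G[R\setminus Y]$. By (F2) and item 3 of Lemma 14, they are adjacent in $B_a$. Applying this along paths of $G[R']$ that start at $u$, we obtain the following.

- $U'$ is a subset of $U_a$ and is connected in $B_a-S_a$.
- Every component of $G[R'\setminus U']$ has at most two neighbors in $U'$, and $\Gamma'$ is a subgraph of $B_a-S_a$.
- Every vertex of $N(R')\cap R$ belongs to $S\cap\beta(a)=S_a$ and is adjacent in $B_a$ to a vertex of $U'$.

The second property shows that $(R',U')$ is a piece. As $S_a$ contains a longest cycle of $B_a$, Lemma 13 gives the bound on $\mathrm{circ}(\Gamma')$.

The graph $B_a$ is a minor of $G[R_0]$, so it has no path on more than $p$ vertices. The first and third properties, together with Observation 7, now give $|N(R')\cap R|\le p$. All other neighbors of $R'$ lie in $N(R)$. ∎

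We can now bound the cost of the scheme.

**Lemma 16.** *Every piece marks $k^{O(1)}$ vertices and has $k^{O(1)}$ children. Moreover, $|W|\le k^{\gamma\lceil\log k\rceil}$ for an absolute integer constant $\gamma$. The set $W$ can be computed from $G[R_0\cup N(R_0)]$ in time polynomial in $|R_0|+k$, using NP queries.*

*Proof.* Skeletons on level $0$ have circumference less than $k$, by tameness. By Lemma 15, skeletons on level $j$ have circumference at most $k/2^j$. A piece on level $j$ can have a child with $U'\ne\emptyset$ only if $k/2^j\ge3$. Hence no level exceeds $\log k+1$. The same lemma shows that a piece on level $j$ satisfies
$$|N(R)|\le(j+1)p\le p^2.$$

In Operation III, we therefore have $|\mathsf{Port}(R)|\le p^8$ and $|A|\le2p^8$. A node has at most $|A|$ busy branches, so $|S_a|\le p(p+2|A|)$ by Observation 7. Thus $|S|=p^{O(1)}$.

Since $N(R\setminus S)\subseteq N(R)\cup S$, the set $\mathsf{Port}(R\setminus S)$ has size $p^{O(1)}$. This bounds the number of children. Similarly, $|\mathsf{Sum}(R)|=p^{O(1)}$, and there are $p^{O(1)}$ pieces on level $0$. None of these exponents depends on the level, so $|W|=k^{O(\log k)}$.

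The pieces on one level are pairwise disjoint, so each level has at most $|R_0|$ of them. Processing a piece takes polynomial time and $k^{O(1)}$ searches for a best passage, a best system of passages or a longest cycle. These searches are carried out with NP queries, as described in Section 2. ∎

The purpose of the scheme is the following statement.

**Lemma 17.** *If $\mathrm{circ}(G)\ge k$, then $V(C)\cap R_0\subseteq W$. In particular, $\mathrm{circ}(G-(R_0\setminus W))\ge k$.*

*Proof.* Pieces on level $0$ have no pockets and are therefore sound. By Lemma 15, all processed pieces are sound.

Let $v\in V(C)\cap R_0$. By Observation 9 and Lemma 11, the component of $G[R_0]$ that contains $v$ also contains a portal of $R_0$. Hence $v$ lies in a piece on level $0$. Let $(R,U)$ be a processed piece of maximum level with $v\in R$.

If $U=\emptyset$, then $R$ is light, and $v$ is marked by Lemma 12. Suppose that $U\neq\emptyset$. If $v\notin S$, then Observation 9 and Lemma 11, applied to $R\setminus S$, show that $v$ lies in a child. This contradicts the choice of $(R,U)$. Hence $v\in S$, and $v$ is marked. ∎

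## 4 The Algorithm

For $k\ge2$, a graph has a path on at least $k$ vertices if and only if adding a universal vertex creates a cycle on at least $k+1$ vertices. It therefore suffices to treat Long Cycle. We may assume that $3\le k\le|V(G)|$. Let $p=k^2$, and let $M=k^{\gamma\lceil\log k\rceil}$ be the bound of Lemma 16.

**Algorithm Specification.** The algorithm maintains a list, which initially contains the 2-connected blocks of $G$. It repeats the following steps.

1. If the list is empty, return No. Otherwise, remove a graph $B$ from the list.
2. If $|V(B)|\le M+1$, ask the oracle whether $\mathrm{circ}(B)\ge k$. If so, return Yes. Otherwise, go to Step 1.
3. Compute a DFS tree of $B$. If some vertex has more than $p$ ancestors, return Yes.
4. Let $v$ be a deepest vertex with more than $M$ proper descendants. Add the subtrees of the children of $v$ to a set $R_0$, one at a time, until $|R_0|>M$.
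5. With neighborhoods taken in $B$, ask the oracle whether $B[R_0]$ has a path on more than $p$ vertices, and whether $B[R_0\cup N(R_0)]$ has a cycle on at least $k$ vertices. If either answer is positive, return Yes.
6. Run the marking scheme on $B$ and $R_0$ to obtain $W$. Add the 2-connected blocks of $B-(R_0\setminus W)$ to the list, and go to Step 1.

**Analysis.** We start with the resources that the algorithm uses.

**Lemma 18.** *The algorithm runs in polynomial time, and its queries have size $(M+k)^{O(1)}$.*

*Proof.* In Step 4, the vertex $v$ exists because the root has more than $M$ proper descendants. The subtree of each child of $v$ has at most $M+1$ vertices, so $M<|R_0|\le2M+1$. All neighbors of $R_0$ are ancestors of $v$, and so $|N(R_0)|\le p$.

Consequently, $R_0$ is tame whenever Step 6 is reached. By Lemma 16, each iteration takes polynomial time and makes queries of the stated size.

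As $|W|\le M<|R_0|$, Step 6 deletes a vertex of the 2-connected graph $B$, and hence also an edge. The total number of edges in the list thus decreases in every iteration. There are at most $|E(G)|+1$ iterations. ∎

**Lemma 19.** *The algorithm returns Yes if and only if $\mathrm{circ}(G)\ge k$.*

*Proof.* Every graph in the list is a 2-connected induced subgraph of $G$. Each answer Yes is justified either by a cycle on at least $k$ vertices or by Proposition 4.

Conversely, suppose that $\mathrm{circ}(G)\ge k$. Initially, some graph in the list has circumference at least $k$. Step 2 never discards such a graph. Step 6 preserves the existence of one, by Lemma 17. Hence the list never becomes empty, and the algorithm returns Yes. ∎

Lemmas 18 and 19 together prove Theorem 1.

**Map graphs.** A graph $H$ is a *map graph* if there is a planar bipartite graph with sides $V(H)$ and $P$ such that two vertices of $H$ are adjacent exactly when they have a common neighbor in $P$ [7]. This class contains all planar graphs and is closed under taking induced subgraphs. We show that on map graphs the recursion stops after one split. As in Jansen's planar kernel [16], we rely on a theorem of Chen and Yu.

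**Proposition 20** ([6]). *Every 3-connected planar graph on $n$ vertices has circumference $\Omega(n^{\log_3 2})$.*

**Lemma 21.** *Let $k\ge3$, and let $H$ be a map graph with $\mathrm{circ}(H)<k$. Every bag of a Tutte decomposition of $H$ has $O(k^{\log 3})$ vertices.*

*Proof.* Draw the bipartite graph that defines $H$ in the plane. For each $z\in P$, join every two neighbors of $z$ that are consecutive around $z$. Call the resulting simple planar graph $H^*$.

The added edges belong to $H$, and $P$ is independent in $H^*$. Skipping the vertices of $P$ therefore turns a cycle of $H^*$ of length at least six into a cycle of $H$ of at least half the length. Hence $\mathrm{circ}(H^*)<2k$.

Let $X$ be a bag with more than three vertices, and let $u,v\in X$ be distinct. Consider a set $Z\subseteq V(H^*)\setminus\{u,v\}$ with $|Z|\le2$. By Proposition 5, $H$ has three internally disjoint $u$–$v$ paths, and one of them avoids $Z$.

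Let $ww'$ be an edge of this path, and let $z\in P$ be adjacent to both $w$ and $w'$. If $z\notin Z$, then $wzw'$ is a path in $H^*-Z$. If $z\in Z$, then $Z$ contains at most one neighbor of $z$. The remaining neighbors are still connected by the edges added around $z$. In both cases, $w$ and $w'$ are connected in $H^*-Z$. Thus $Z$ does not separate $u$ from $v$ in $H^*$.

It follows that any two vertices of $X$ share a bag in a Tutte decomposition of $H^*$. By the Helly property of subtrees, one bag contains all of $X$. Its torso is a 3-connected planar minor of $H^*$ with at least $|X|$ vertices and circumference less than $2k$. Proposition 20 gives the bound. ∎

*Proof of Theorem 3.* We run the same algorithm with a smaller value of $M$. For Long Path, we root the DFS tree at the added universal vertex whenever $B$ contains it. That vertex then never belongs to $R_0$. So for both problems, $B[R_0]$ is a map graph.

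The skeleton of a piece $(R,R)$ on level $0$ is the map graph $B[R]$, whose circumference is less than $k$. By Lemma 21, once $k$ exceeds an absolute constant, all its bags have at most $p=k^2$ vertices. Then $S=Y$ in Operation III, and every child has $U'=\emptyset$. There are only two levels, and Lemma 16 gives $|W|=k^{O(1)}$. For smaller $k$, the general bound of Lemma 16 is a constant.

We may therefore take $M=k^{O(1)}$. Lemmas 18 and 19 hold for this value as well, since they use only $|W|\le M$. Finally, every query can be translated into an instance on a planar graph, which is a map graph. ∎
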